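\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\hvol}{h_{\mathrm{vol}}}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\newtheorem{MainCor}[MainThm]{Corollary}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Thm]{Definition}
\newtheorem{Remark}[Thm]{Remark}

\title[Entropy of transitive geodesic flows]{Entropy of transitive geodesic flows\\ of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

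\begin{document}

\begin{abstract}
We prove that the geodesic flow of a Riemannian 2-sphere cannot have both a dense orbit and zero topological entropy. This was known only under a conjugate point assumption, such as positive curvature. In higher genus we prove that, if the topological entropy equals the volume entropy, then every non-minimal geodesic is confined between two homotopic shortest closed geodesics. As a consequence, a transitive geodesic flow of a closed orientable surface attains Manning's lower bound if and only if it has no conjugate points. No genericity is assumed. The proofs shorten curves inside regions cut out by geodesics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed connected orientable surface with a $C^\infty$ Riemannian metric, $\phi_t:SM\to SM$ its geodesic flow, and $\htop$ the topological entropy of $\phi_t$. The flow is \emph{transitive} when it has a dense orbit, for instance when the Liouville measure is ergodic. Since the flow preserves volume, the vectors with dense forward orbit then form a residual set.

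Can a geodesic flow be transitive and have zero entropy? For non-reversible Finsler metrics it can: Katok \cite{Kat73} constructed ergodic examples arbitrarily close to the round 2-sphere. For Riemannian metrics the answer is negative in positive genus. In genus at least two the entropy is always positive \cite{Din71}. On the torus, Glasmachers--Knieper \cite{GK} proved that zero entropy forces a non-constant continuous first integral.

On the 2-sphere, the best result so far is due to Schr\"oder \cite{Sch15,Sch16}. He proved that transitivity implies positive entropy under a conjugate point assumption, which holds in positive curvature. The assumption reduces the flow to a diffeomorphism of a Birkhoff annulus, to which the theory of Franks--Handel \cite{FH12} applies. This reduction can fail when there are simple closed geodesics without conjugate points, as there are in the classical ergodic examples \cite{Don88,BG89}. Birkhoff sections still exist, by the work of Contreras--Knieper--Mazzucchelli--Schulz \cite{CKMS} and Alves--Mazzucchelli \cite{AM24}. However, these results do not control the genus of the section, whereas \cite{FH12} requires genus zero. Our first theorem settles the general case.

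\begin{MainThm}\label{mt:sphere}
If the geodesic flow of a Riemannian 2-sphere is transitive, then it has positive topological entropy.
\end{MainThm}

Together with \cite{Din71,GK}, this gives the following statement.

\begin{MainCor}\label{c:all}
Every transitive geodesic flow of a closed orientable Riemannian surface has positive topological entropy.\hfill\qed
\end{MainCor}

In higher genus, the natural benchmark for $\htop$ is not zero but the \emph{volume entropy} $\hvol$, the exponential growth rate of the area of balls in the universal cover $X$. Manning \cite{Man79} proved that $\htop\geq\hvol$, and Freire--Ma\~n\'e \cite{FM82} that equality holds when there are no conjugate points. Our second theorem is a converse, which to our knowledge is new.

A geodesic of $X$ is \emph{minimal} when it realizes the distance between any two of its points. There are no conjugate points if and only if all geodesics of $X$ are minimal. In genus at least two, the minimal geodesics invariant under a non-trivial deck transformation $\tau$ are called the \emph{axes} of $\tau$. By Morse \cite{Mor24}, they are pairwise disjoint, and project to the shortest closed geodesics in the free homotopy class of $\tau$. The two outermost axes bound a closed region, possibly reduced to a single axis, which we call the \emph{strip} of $\tau$.

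\begin{MainThm}\label{mt:Manning}
Let $(M,g)$ be a closed orientable Riemannian surface of genus at least two such that $\htop=\hvol$. Then every non-minimal geodesic of the universal cover is contained in the strip of some deck transformation.
\end{MainThm}

\begin{MainCor}\label{c:rigidity}
Let $(M,g)$ be a closed connected orientable Riemannian surface satisfying one of the following two conditions:
\begin{itemize}
\item[(i)] The geodesic flow is transitive.
\item[(ii)] The genus is at least two, and every non-trivial free homotopy class contains a unique shortest closed geodesic.
\end{itemize}
Then $\htop=\hvol$ if and only if there are no conjugate points.
\end{MainCor}

\begin{proof}
One implication is \cite{FM82}. Assume that $\htop=\hvol$. Under (ii), every strip is a single axis, so all geodesics are minimal by Theorem~\ref{mt:Manning}.

Under (i), Corollary~\ref{c:all} gives $\hvol>0$, so the genus is at least two. If there were conjugate points, the vectors with non-minimal geodesic would form a non-empty open set, which would contain a vector with dense orbit. By Theorem~\ref{mt:Manning}, a lift of this geodesic lies in a strip. The translates of the strip form a locally finite family, so by density every geodesic of $X$ would lie in one of them. This is absurd, since any two points at infinity are joined by a minimal geodesic.
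\end{proof}

Surfaces of genus at least two without conjugate points have transitive geodesic flow \cite{Ebe72}. They are therefore characterized, among all closed orientable surfaces, by transitivity together with $\htop=\hvol$.

\begin{Remark}
The strips in Theorem~\ref{mt:Manning} do occur. Cut a hyperbolic surface along a simple closed geodesic of length $2\pi r_0$, and smoothly insert a band of revolution $ds^2+r(s)^2d\vartheta^2$, $|s|\leq1$. We require $r(\pm1)=r_0$, $r>r_0$ in between, and that $r$ has a non-degenerate maximum, which creates conjugate points.

A geodesic entering the band has Clairaut constant $|p|<r_0$ and crosses it. Along the crossing, $(r^2-p^2)^{1/2}$ is a positive Jacobi field whose derivative vanishes at both ends. By Sturm comparison, a Jacobi field entering with $J>0$, $J'\geq0$ stays positive and exits with $J'\geq0$. Hence points outside the band have no conjugate points, and all geodesics not contained in the open band are minimal in $X$. The minimal geodesics carry entropy $\hvol$ by \cite{GKOS}, and the integrable flow in the band carries none. Thus $\htop=\hvol$.\hfill\qed
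\end{Remark}

Our starting point is the main idea of \cite{CKMS}. Running the curve shortening flow inside a region bounded by geodesics shows that the orbits that fail to return to a Birkhoff annulus are captured by simple closed geodesics without conjugate points. There, such a geodesic is an obstruction to be removed. Here it is the source of entropy. The orbits that narrowly escape capture wind around it many times, so the partially defined return map has infinite twist, and transitivity turns this twist into a horseshoe. We cannot assume non-degeneracy, so there are no stable manifolds to intersect, and we rely on planar topology and area preservation instead. In higher genus we minimize length under constraints placed along minimal geodesics, and obtain many geodesics that are only locally minimizing.

Several ingredients come from elsewhere. Convex foliations were built from the curve shortening flow by Betel\'u--Gulliver--Littman \cite{BGL02}. Horseshoes produced by infinite twist go back to the study of Sitnikov's problem \cite{Mos73}, and we detect them by stretching paths, as in \cite{KY01}. Constrained minimization across gaps is due to Mather \cite{Mat91}; see also \cite{BR02}. The use of a divergent Poincar\'e series to obtain a strict inequality follows \cite{DOP00}. Theorem~\ref{mt:Manning} also relies on Schr\"oder's theorem on minimal rays \cite{Sch17}.

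\subsection{Organization of the paper}
Section~\ref{s:prelim} collects the background. In Section~\ref{s:necks} we describe how geodesics traverse a disk bounded by a simple closed geodesic, and prove a criterion for positive entropy. In Section~\ref{s:detours} we construct non-minimal geodesics in higher genus and count them. Theorems~\ref{mt:sphere} and~\ref{mt:Manning} are proved in Section~\ref{s:proofs}.

\section{Preliminaries}\label{s:prelim}

\subsection{The curve shortening flow}\label{ss:csf}
Under the curve shortening flow, a smooth embedded circle in $(M,g)$ moves with velocity equal to its curvature vector, and stays embedded \cite{Gag90}. Its geodesic curvature $k$ evolves by $\partial_sk=k''+k^3+Kk$, where $K$ is the Gaussian curvature. By the maximum principle, if $k$ is nowhere zero initially, it remains so.

By Grayson's theorem \cite{Gra89}, either the circle shrinks to a point in finite time, or it exists for all times and $k\to0$ uniformly. In the second case a subsequence converges in $C^2$ to a closed geodesic, which is simple because $M$ is orientable (see \cite[Sect.~2.1]{CKMS}).

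\subsection{Birkhoff annuli}\label{ss:annuli}
Every Riemannian 2-sphere has at least two simple closed geodesics with conjugate points \cite{DMMS}; see also \cite[Sect.~1]{CKMS}. Let $c:\R/\Z\to S^2$ be one of them, and $D$ one of the two open disks that it bounds. A unit vector at $c(x)$ pointing into $\overline D$ is determined by its angle $\theta\in[0,\pi]$ with $\dot c(x)$. In this way we identify both Birkhoff annuli of $c$ with
\[
A:=\R/\Z\times[0,\pi].
\]
The boundary circles of $A$ are denoted by $\partial_0$ and $\partial_\pi$. We write $|\cdot|$ for the area given by $\sin\theta\,dx\,d\theta$.

If the geodesic entering $D$ at $z\in\interior(A)$ comes back to $c$, we let $P(z)\in\interior(A)$ be its velocity at the first return. The map $P$ is an area-preserving diffeomorphism between open subsets of $A$.

It is classical that $P$ is defined near $\partial A$ and extends smoothly to it. Indeed, the signed distance from $c$ along the geodesic, divided by $\sin\theta$, extends smoothly to $\theta\in\{0,\pi\}$. There it equals a Jacobi field vanishing at time zero. Since $c$ is periodic and has conjugate points, this field has a first positive zero, which is simple, and the implicit function theorem applies. In particular, geodesics sufficiently close to $\pm\dot c$ meet $c$ within a bounded time.

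We need the following part of \cite[Th.~1.2 and~1.4]{FH12}, applied to the sphere obtained by collapsing the two boundary circles.

\begin{Thm}[Franks--Handel]\label{t:FH}
Let $F$ be a smooth area-preserving diffeomorphism of $A$ that is isotopic to the identity, has infinite order, has zero topological entropy, and has a fixed point in $\interior(A)$. Then some $F$-invariant open annulus carries a non-constant continuous $F$-invariant function, namely the rotation number.\hfill\qed
\end{Thm}

\subsection{Minimal geodesics}\label{ss:minimal}
Assume that $M$ has genus at least two. Let $d$ be the distance on the universal cover $X$, and $\Gamma$ the deck group. A \emph{segment}, \emph{ray}, or \emph{line} is a minimal geodesic defined on a compact interval, on $[0,\infty)$, or on $\R$ respectively. The space $X$ is Gromov hyperbolic, and $\overline X=X\cup\partial X$ is a closed disk. We use the following standard facts \cite{Mor24,BH99}.

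\begin{itemize}
\item[(i)] Any two distinct points of $\overline X$ are joined by a minimal geodesic. If the endpoints of a sequence of minimal geodesics converge to two distinct points, a subsequence converges in $\overline X$ to a minimal geodesic joining them. Two distinct lines meet at most once, and transversely.

\item[(ii)] The \emph{excess}
\[
e_{x,y}(q):=d(x,q)+d(q,y)-d(x,y)
\]
differs by a bounded amount from twice the distance between $q$ and any segment from $x$ to $y$.

\item[(iii)] Every $\Gamma$-orbit in $\partial X$ is dense. Every sequence of distinct elements of $\Gamma$ has a subsequence converging to a point $\alpha\in\partial X$, locally uniformly on the complement in $\overline X$ of a point $\omega\in\partial X$.

\item[(iv)] For $o\in X$, the series $\sum_{\tau\in\Gamma}e^{-\hvol\, d(o,\tau o)}$ diverges \cite{Coo93}.
\end{itemize}

A point $\xi\in\partial X$ is \emph{periodic} if it is fixed by a non-trivial $\tau\in\Gamma$. In this case we denote by $S(\xi)$ the strip of $\tau$, and otherwise we set $S(\xi)=\varnothing$. There are only countably many periodic points.

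\begin{Thm}[Morse, Schr\"oder]\label{t:branching}
Let $r$ be a ray with endpoint $\xi$ such that $r(0)\notin S(\xi)$. Then $r$ is disjoint from $S(\xi)$ and, for each $t>0$, the restriction $r|_{[t,\infty)}$ is the only ray from $r(t)$ to $\xi$.\hfill\qed
\end{Thm}

For non-periodic $\xi$ this is the main result of \cite{Sch17}. For periodic $\xi$, Morse's theory \cite{Mor24} (see also \cite{Sch17}) shows that such rays avoid the strip and are asymptotic to its nearest boundary axis. A second ray from $r(t)$ would then be asymptotic to $r$, and rounding the corner at $r(t)$ would contradict the minimality of $r$.

\section{Caps and necks on 2-spheres}\label{s:necks}

In this section $c$, $D$, $A$, and $P$ are as in Section~\ref{ss:annuli}.

\subsection{Convex foliations}

\begin{Lemma}\label{l:foliation}
There is a $C^1$-continuous family of pairwise disjoint oriented smooth embedded circles $\sigma_s$, $s\geq0$, with $\sigma_0=c$ and the following properties. For $s>0$, the circle $\sigma_s$ lies in $D$, and its curvature vector is nowhere zero and points to the side not containing $c$. Moreover, one of the following holds:
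\begin{itemize}
\item[(i)] The circles $\sigma_s$, $s>0$, foliate the complement of a point in $D$.
\item[(ii)] As $s\to\infty$, they converge in $C^1$ to a simple closed geodesic $c'\subset D$, and they foliate the open annulus between $c$ and $c'$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $u>0$ be the first periodic eigenfunction of the Jacobi operator of $c$, so that $u''+Ku=\mu u$. If $\mu\leq0$, Sturm comparison would exclude conjugate points, so $\mu>0$. Let $\nu$ be the unit normal of $c$ pointing into $D$. The curves $\sigma_s=\exp_c(su\nu)$ have geodesic curvature $s\mu u+O(s^2)$, and thus have the required properties for $s$ in some interval $[0,s_1]$.

We continue the family by evolving $\sigma_{s_1}$ under the curve shortening flow. The curvature stays positive, so the circles move strictly inward and are nested. If they shrink to a point, we obtain (i) after reparametrizing $s$. Otherwise a subsequence converges to a simple closed geodesic $c'$. Since the circles are nested and their curvature tends to zero, the whole family converges to $c'$ in $C^1$.
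\end{proof}

We call $D$ a \emph{cap} in case (i), and a \emph{neck} in case (ii). Let $Z$ be the union of the leaves $\sigma_s$ with $s>0$, and $f:Z\cup c\to[0,\infty)$ the function equal to $s$ on $\sigma_s$.

Along a geodesic in $Z$, the function $f$ is strictly monotone near any time at which the geodesic is transverse to the leaves. By convexity, it has a strict local maximum at each tangency. In particular,
\begin{equation}\label{e:no_min}
\text{$f$ has no local minimum along a geodesic in $Z$.}
\end{equation}

\begin{Lemma}\label{l:bounded}
For each $s>0$, the geodesic arcs contained in $\{0<f\leq s\}$ have bounded length.
\end{Lemma}

\begin{proof}
Assume not, and consider all limits of sequences of unit vectors $v_n$ whose geodesics stay in $\{0<f\leq s\}$ during $[-n,n]$. They form a non-empty compact invariant set. None of these limits is based on $c$, since geodesics close to such a vector meet $c$ within a bounded time. Hence $f$ attains a positive minimum on the projection of this set, contradicting~\eqref{e:no_min}.
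\end{proof}

\begin{Lemma}\label{l:cap}
If $D$ is a cap, then it contains no geodesic half-line, and $P$ is a smooth diffeomorphism of $A$ isotopic to the identity.
\end{Lemma}

\begin{proof}
Set $f=\infty$ at the center of the foliation. Along a geodesic half-line in $D$, the function $f$ would be eventually monotone by~\eqref{e:no_min}. Its limit cannot be finite by Lemma~\ref{l:bounded}. It cannot be infinite either, since a geodesic does not converge to a point. Thus $P$ and $P^{-1}$ are defined everywhere. They preserve each boundary circle together with its orientation.
\end{proof}

\subsection{The return map of a neck}

\begin{Definition}
A \emph{collar} is a connected open neighborhood $\Omega\subset A$ of $\partial_0$ together with a connected open neighborhood $E\subset A\setminus\Omega$ of $\partial_\pi$, called its \emph{exterior}, such that $\Omega\cup E$ has full area.

A \emph{displacement} of a map $T:Y\to A$, where $Y\subset A$, is a continuous function $\Delta:Y\to\R$ such that $x\circ T=x+\Delta$ modulo $1$. It is \emph{proper} when $\{\Delta\leq N\}$ is compact for every $N\in\R$.\hfill\qed
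\end{Definition}

\begin{Lemma}\label{l:neck}
If $D$ is a neck, then $P$ restricts to a homeomorphism $\Omega\to\Omega'$ between two collars, and this restriction has a proper displacement.
\end{Lemma}

\begin{proof}
Let $\beta$ be a closed 1-form on $\overline Z$ that restricts to $dx$ on $c$ and is positive on $\dot c'$. Choose disjoint neighborhoods $\NN^\pm\subset SM$ of the orbits $\pm\dot c'$ such that $\beta$ is bounded from below by a positive constant on $\NN^+$.

By compactness, there is $s_0>0$ with two properties. First, the positive and negative unit tangent vectors of the leaves $\sigma_s$ with $s\geq s_0$ lie in $\NN^+$ and $\NN^-$ respectively. Second, the velocity of any geodesic arc of length at least $1$ in $\{f\geq s_0\}$ lies entirely in $\NN^+$ or entirely in $\NN^-$.

By~\eqref{e:no_min} and Lemma~\ref{l:bounded}, $\interior(A)$ is the disjoint union of five sets, according to the behavior of the geodesic entering $D$:
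\begin{itemize}
\item $R^\pm$: it becomes positively, respectively negatively, tangent to a leaf, and then returns to $c$.
\item $S^\pm$: it stays in $Z$, the function $f$ increases to infinity along it, and its velocity eventually lies in $\NN^\pm$.
\item $C$: it reaches $c'$ before returning to $c$.
\end{itemize}

Follow the geodesic backward from a unit vector tangent to a leaf, or from a vector crossing $c'$ out of $Z$. The function $f$ decreases, so the geodesic reaches $c$. Hence each $R^\pm$ is the image of $Z$ under a continuous injection, and $C$ is the image of an open Birkhoff annulus of $c'$. These three sets are therefore open and connected.

The sets $S^\pm$ have zero area, because their forward orbits never return to $c$ and $SM$ has finite volume. Geodesics entering at an angle close to $0$ or $\pi$ stay $C^1$-close to $c$ until they return. Thus $\Omega:=\partial_0\cup R^+$ and $\partial_\pi\cup R^-$ are open and connected.

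We claim that
\[
E:=\partial_\pi\cup R^-\cup S^-\cup C
\]
is open. Let $z\in S^-$. For $z'$ close to $z$, the geodesic of $z'$ spends a unit of time in $\{f>s_0\}$, with velocity in $\NN^-$, before any tangency with a leaf. Its velocity remains in $\NN^-$ for as long as $f$ increases. Hence $z'\notin R^+\cup S^+$, which proves the claim.

By symmetry $\Omega\cup S^+\cup C$ is open, so its complement $E\setminus C$ is closed in $A$. A component of $E$ disjoint from $C$ would then be both open and closed in $A$, which is impossible. Since $C$ is connected, so is $E$. Thus $\Omega$ is a collar with exterior $E$.

Reversing time shows that $\Omega':=P(\Omega)$ is the image of $\partial_\pi\cup R^-$ under $(x,\theta)\mapsto(x,\pi-\theta)$. It is therefore a collar as well.

For $z\in R^+$, let $\Delta(z)$ be the integral of $\beta$ along the geodesic arc from $z$ to $P(z)$. This extends continuously to $\partial_0$, and is a displacement. As $z$ leaves the compact subsets of $\Omega$, the point of tangency tends to $c'$. The part of the arc in $\{f\geq s_0\}$ then has length tending to infinity and velocity in $\NN^+$. The rest of the arc has bounded length by Lemma~\ref{l:bounded}. Hence $\Delta(z)\to+\infty$.
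\end{proof}

\subsection{A criterion for positive entropy}
The \emph{width} of a path in $A$ is the oscillation of a lift to $\R$ of its $x$-coordinate. A \emph{cross-cut} is a path from $\partial_0$ to $\partial_\pi$. A cross-cut of width $w$ meets every path of width larger than $w+1$, as one sees in the universal cover of $A$.

\begin{Lemma}\label{l:horseshoe}
Let $Y,Y'\subset A$ be open sets with $\partial_0\subset Y$ and $\partial_\pi\cap Y=\varnothing$. Let $T:Y\to Y'$ be a homeomorphism with a proper displacement $\Delta$. Assume that there are cross-cuts $\lambda,\lambda'$ such that:
\begin{itemize}
\item[(i)] $\lambda\cap Y'$ is contained in a compact subset of $Y$,
\item[(ii)] $\lambda'\cap Y\cap Y'$ is contained in a compact subset of $Y'$.
\end{itemize}
Then $T$ has positive topological entropy on a compact forward invariant subset of $Y\cap\interior(A)$.
\end{Lemma}

\begin{proof}
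Fix $N$ strictly larger than the supremum of $\Delta$ over each of the sets $\partial_0$, $\lambda\cap Y'$, and $T^{-1}(\lambda'\cap Y\cap Y')$. Fix $W$ such that $\lambda$ and $\lambda'$ have width less than $W-1$. Set
\[
I_0:=[N,N+2W],\qquad I_1:=[N+3W,N+5W].
\]
Let $\PP$ be the family of paths in $Y$ of width at most $W$ along which $\Delta$ takes both values $N$ and $N+5W$.

Since $\Delta$ is proper, any path of width at most $W$ that joins $\{\Delta<N\}$ to $A\setminus Y$ has a subpath in $\PP$. This applies to $\lambda'$, so $\PP\neq\varnothing$.

Let $\alpha\in\PP$ and $k\in\{0,1\}$. Choose a subpath of $\alpha$ on which the range of $\Delta$ is exactly $I_k$. Its image under $T$ has width at least $2W-W$, and so contains a subpath $\alpha'\subset Y'$ of width exactly $W$.

The path $\alpha'$ meets $\lambda$, necessarily at a point of $\{\Delta<N\}$. It also meets $\lambda'$. This happens at a point outside $Y$, because $\Delta\geq N$ on $T^{-1}(\alpha')$. Therefore $\alpha'$ has a subpath in $\PP$.

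By induction and compactness, for each sequence $(k_j)\in\{0,1\}^{\mathbb N}$ there is a point $z$ with $\Delta(T^jz)\in I_{k_j}$ for all $j\geq0$. These points form a compact forward invariant subset of $\interior(A)$, which has the full shift on two symbols as a factor.
\end{proof}

\section{Detours on surfaces of higher genus}\label{s:detours}

In this section we use the setting of Section~\ref{ss:minimal}.

\begin{Definition}\label{d:detour}
A \emph{detour} consists of a line $\Sigma$, a compact interval $I\subset\Sigma$, a number $\delta>0$, and open subsets $U,V\subset\overline X$. The sets $U$ and $V$ meet $\partial X$ and lie in different components of $\overline X\setminus\overline\Sigma$. For all $x\in U\cap X$ and $y\in V\cap X$, we require:
\begin{itemize}
\item[(i)] $e_{x,y}\geq\delta$ on $I$,
\item[(ii)] the minimum of $e_{x,y}|_I$ is not attained at an endpoint of $I$.\hfill\qed
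\end{itemize}
\end{Definition}

The next two theorems are the goal of this section.

\begin{Thm}\label{t:gain}
If there is a detour, then $\htop>\hvol$.
\end{Thm}

\begin{Thm}\label{t:cover}
If there is no detour, then for every non-periodic $\eta\in\partial X$ and every $p\in X$ there is a line through $p$ with endpoint $\eta$.
\end{Thm}

\begin{proof}[Proof of Theorem~\ref{t:gain}]
Fix $o\in I$, and write $|\tau|:=d(o,\tau o)$ and $C:=2\diam(I)$. Choose $\eta\in U\cap\partial X$ and $\xi\in V\cap\partial X$.

For $\ell\geq C$ large enough, every ray from $I$ to $\eta$ is in $U$ at time $\ell$, and every ray from $I$ to $\xi$ is in $V$ at time $\ell$. By compactness, there are open neighborhoods $U'\subset U$ of $\eta$ and $V'\subset V$ of $\xi$ such that every segment from $I$ to $U'$, respectively $V'$, is longer than $\ell$ and is in $U$, respectively $V$, at time $\ell$. Set
\[
\GG_0:=\big\{\tau\in\Gamma\ \big|\ \tau(\overline X\setminus U')\subset V'\big\}.
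\]

By fact (iii) of Section~\ref{ss:minimal}, there is a finite set $F\subset\Gamma$ such that $\partial X$ is covered by the sets $a^{-1}V'$, $a\in F$, and also by the sets $bU'$, $b\in F$. Suppose that $\tau_n\to\alpha$ away from $\omega$, and choose $a,b\in F$ with $a\alpha\in V'$ and $b^{-1}\omega\in U'$. Then $a\tau_nb\in\GG_0$ for $n$ large. Hence all but finitely many elements of $\Gamma$ lie in $F^{-1}\GG_0F^{-1}$, and the series in fact (iv) still diverges when restricted to $\GG_0$.

Fix $B>2\ell+C+\delta$. Let $\GG$ be a maximal subset of $\{\tau\in\GG_0\,|\,|\tau|\geq B\}$ such that $d(\tau o,\tau'o)\geq B$ for distinct $\tau,\tau'\in\GG$. Balls of radius $B$ contain boundedly many orbit points, so
\begin{equation}\label{e:diverges}
\sum_{\tau\in\GG}e^{-\hvol|\tau|}=\infty.
\end{equation}

We now associate a geodesic to each word $w=(\tau_1,...,\tau_k)\in\GG^k$. Fix $x_0\in U'\cap X$ and $y_0\in V'\cap X$. Set $\rho_0:=\mathrm{id}$, $\rho_j:=\tau_1\cdots\tau_j$, $q_{-1}:=x_0$, and $q_{k+1}:=\rho_ky_0$. Choose points $q_j\in\rho_jI$, $0\leq j\leq k$, that minimize
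\[
\sum_{j=0}^{k+1}d(q_{j-1},q_j),
\]
and join consecutive points by segments.

By the definition of $\GG_0$, we have $q_{j-1}\in\rho_jU'$ and $q_{j+1}\in\rho_jV'$. By Definition~\ref{d:detour}(ii), $q_j$ is an interior point of $\rho_jI$. The first variation formula shows that the two velocities at $q_j$ have the same component along $\rho_j\Sigma$. The two segments lie on opposite sides of this line, so the velocities agree. We thus obtain a unit speed geodesic $\gamma_w$ with $\gamma_w(0)=x_0$.

Let $t_j$ be the time at which $\gamma_w$ passes through $q_j$. Then $t_j-t_{j-1}\geq B-C>2\ell$ for $1\leq j\leq k$. Moreover $t_{k+1}\leq L(w)+C'$, where
\[
L(w):=\sum_{j=1}^k(|\tau_j|+C)
\]
and $C'$ is independent of $w$ and $k$. The choice of $\ell$ and Definition~\ref{d:detour}(i) give
\begin{equation}\label{e:defect}
d\big(\gamma_w(t_j-\ell),\gamma_w(t_j+\ell)\big)\leq2\ell-\delta,\qquad 0\leq j\leq k.
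\end{equation}

Fix $\epsilon>0$ smaller than $\delta/2$ and than half the injectivity radius of $M$. Let $w,w'\in\GG^k$ satisfy $L(w),L(w')\leq T$, and assume that
\[
d(\gamma_w(t),\gamma_{w'}(t))\leq\epsilon,\qquad\forall t\in[0,T+C'].
\]
We claim that $w=w'$. We prove by induction that $\rho_j=\rho_j'$ and $|t_j-t_j'|\leq\ell$, which is clear for $j=0$.

Assume this for $j-1$, and say $t_j\leq t'_j$. By~\eqref{e:defect}, $\gamma_{w'}$ is not minimal on $[t_j-\ell,t_j+\ell]$. It is minimal on $[t'_{j-1},t'_j]$, and $t'_{j-1}<t_j-\ell$. Hence $t_j'<t_j+\ell$. It follows that $d(\tau_jo,\tau_j'o)\leq\ell+\epsilon+C<B$, and so $\tau_j=\tau_j'$. This proves the claim.

All the $\gamma_w$ start at $x_0$. If two of them stay $\epsilon$-close after projection to $M$, they stay $\epsilon$-close in $X$. So the words $w\in\GG^k$ with $L(w)\leq T$ give a $(T+C',\epsilon)$-separated subset of $SM$. For each $s>\htop$, their number is therefore at most $C_se^{sT}$, with $C_s$ independent of $k$ and $T$. Consequently, for each $s>\htop$,
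\[
\Big(\sum_{\tau\in\GG}e^{-s(|\tau|+C)}\Big)^k=\sum_{w\in\GG^k}e^{-sL(w)}
\]
is bounded independently of $k$. The sum in parentheses is thus at most $1$. By monotone convergence the same holds for $s=\htop$, and~\eqref{e:diverges} gives $\htop>\hvol$.
\end{proof}

Theorem~\ref{t:cover} requires two lemmas. Fix a non-periodic $\eta\in\partial X$ and any $\xi\in\partial X\setminus\{\eta\}$. Let $H$ be the component of $X\setminus S(\xi)$ whose closure contains $\eta$. By Theorem~\ref{t:branching}, the lines from $\eta$ to $\xi$ are pairwise disjoint and contained in $H$.

\begin{Lemma}\label{l:excess}
As $x\to\eta$ and $y\to\xi$, the functions $e_{x,y}$ converge on $H$ to a function $e\geq0$. The zero set of $e$ is the union of the lines from $\eta$ to $\xi$.
\end{Lemma}

\begin{proof}
Fix $o\in X$. A horofunction at $\xi$ is a limit $b$ of functions $d(y_n,\cdot)-d(y_n,o)$ with $y_n\to\xi$. Every point is the origin of a ray to $\xi$ along which $b$ decreases at unit speed.

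Let $b,b'$ be two horofunctions at $\xi$, and let $r$ be such a ray for $b$ starting in $H$. By Theorem~\ref{t:branching}, the ray for $b'$ issuing from $r(t)$, $t>0$, is part of $r$. So $b'$ decreases at unit speed along $r$ too. The two 1-Lipschitz functions therefore have the same gradient almost everywhere in $H$, and $b-b'$ is constant on $H$. The same argument shows that the horofunctions at $\eta$ agree up to constants on all of $X$.

Let $x_n\to\eta$ and $y_n\to\xi$. Along a subsequence, $e_{x_n,y_n}$ converges locally uniformly to $e=b_\eta+b_\xi+\mathrm{const}$, where $b_\eta,b_\xi$ are horofunctions. This limit is non-negative, and vanishes on a limit of segments from $x_n$ to $y_n$, which is a line in $H$. Hence
\[
e|_H=b_\eta+b_\xi-\min_H(b_\eta+b_\xi),
\]
which does not depend on the sequences.

Taking $x_n,y_n$ on a given line from $\eta$ to $\xi$ shows that $e$ vanishes on it. Conversely, if $e(q)=0$, the segments from $x_n$ to $q$ and from $q$ to $y_n$ subconverge to two rays whose union is a line.
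\end{proof}

\begin{Lemma}\label{l:gap}
If there are two distinct lines from $\eta$ to $\xi$ with no other such line between them, then there is a detour.
\end{Lemma}

\begin{proof}
Let $\Sigma$ be a line whose endpoints separate $\eta$ from $\xi$. It crosses the two given lines at points $p_1,p_2$. Let $o\in\Sigma$ lie strictly between $p_1$ and $p_2$. By Lemma~\ref{l:excess}, there are open neighborhoods $U_0$ of $\eta$ and $V_0$ of $\xi$, with closures on opposite sides of $\overline\Sigma$, such that
\[
e_{x,y}(p_i)<\min\{1,e_{x,y}(o)\},\qquad\forall x\in U_0\cap X,\ y\in V_0\cap X,\ i=1,2.
\]
In particular, no line from $U_0$ to $V_0$ passes through $o$. By facts (i) and (ii) of Section~\ref{ss:minimal}, we also have $e_{x,y}(q)>1$ for all such $x,y$ whenever $q\in\Sigma$ is far enough from $o$.

Choose four distinct points $\eta_1,\eta_2\in U_0\cap\partial X$ and $\xi_1,\xi_2\in V_0\cap\partial X$ such that the pairs $\{\eta_1,\xi_1\}$ and $\{\eta_2,\xi_2\}$ are unlinked. The lines from $\eta_1$ to $\xi_1$ are disjoint from those from $\eta_2$ to $\xi_2$. So, for a suitable orientation of $\Sigma$, all crossings of the first family with $\Sigma$ precede all crossings of the second one.

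Hence, for some $j\in\{1,2\}$, all lines from $\eta_j$ to $\xi_j$ avoid one of the two closed half-lines of $\Sigma$ bounded by $o$. Let $I$ be a long interval in this half-line with endpoint $o$. It contains one of the points $p_i$, so Definition~\ref{d:detour}(ii) holds for all $x\in U_0\cap X$ and $y\in V_0\cap X$.

Finally, Definition~\ref{d:detour}(i) holds for some $\delta>0$ and some neighborhoods $U\subset U_0$ of $\eta_j$ and $V\subset V_0$ of $\xi_j$. Otherwise there would be $x_n\to\eta_j$, $y_n\to\xi_j$, and $q_n\in I$ with $e_{x_n,y_n}(q_n)\to0$. In the limit we would obtain a line from $\eta_j$ to $\xi_j$ that meets $I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cover}]
Assume that no line with endpoint $\eta$ passes through $p$. Consider the set of those $\xi\in\partial X\setminus\{\eta\}$ such that $p$ lies to the left of some line from $\eta$ to $\xi$, and the analogous set for the right side. These two sets are closed and cover the interval $\partial X\setminus\{\eta\}$. Each of them contains a neighborhood of one of its ends. They therefore share a point $\xi$.

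The lines from $\eta$ to $\xi$ form a compact, totally ordered family, with members on both sides of $p$. The two members nearest to $p$, one on each side, satisfy the assumption of Lemma~\ref{l:gap}. So there is a detour.
\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

\subsection{Proof of Theorem~\ref{mt:sphere}}
Assume that the geodesic flow of $(S^2,g)$ is transitive. Let $c$ be a simple closed geodesic with conjugate points, $D_1,D_2$ the two disks that it bounds, and $P_1,P_2$ the corresponding maps. Where it is defined, $T:=P_1\circ P_2$ is the first return map to the Birkhoff annulus pointing into $D_2$.

Suppose first that both disks are caps. Here we argue as Schr\"oder does in \cite{Sch15}. By Lemma~\ref{l:cap}, $T$ is a smooth area-preserving diffeomorphism of $A$, and it has a dense orbit. A second closed geodesic must cross $c$, so some iterate $T^q$ has a fixed point in $\interior(A)$.

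Assume that $\htop=0$. The return time is bounded and circle homeomorphisms have zero entropy, so $T$ has zero entropy by the variational principle and Abramov's formula. Theorem~\ref{t:FH} then gives a non-constant continuous $T^q$-invariant function on a $T^q$-invariant open annulus. This is impossible, since such a function takes at most $q$ values on the dense orbit of $T$.

From now on, at least one of the disks is a neck. If $D_i$ is a neck, we restrict $P_i$ to the homeomorphism $\Omega_i\to\Omega_i'$ of Lemma~\ref{l:neck}, and denote by $E_i,E_i'$ the exteriors of these collars. If $D_i$ is a cap, we set $\Omega_i=\Omega_i'=A$ and $E_i=E_i'=\varnothing$. In both cases $P_i$ has a proper displacement $\Delta_i$.

We label the disks so that $|\Omega_1|\leq|\Omega_2|$. Then $D_1$ is a neck. The map $T$ is defined on
\[
\DD:=P_2^{-1}(\Omega_1\cap\Omega_2'),
\]
takes values in $\Omega_1'$, and has the proper displacement $\Delta:=\Delta_2+\Delta_1\circ P_2$. The open set
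\[
\EE:=E_2\cup P_2^{-1}(E_1\cap\Omega_2')
\]
is disjoint from $\DD$, and $\DD\cup\EE$ has full area.
\vspace{3pt}

\emph{Step 1: $\Omega_1'\cap\EE\neq\varnothing$.} Otherwise almost every point of $\Omega_1'$ lies in $\DD$. Since $T$ preserves area, almost every point of $\Omega_1'$ then has all its forward iterates in $\Omega_1'$. The corresponding forward orbits of the flow never cross the annulus in $E_1'\cap\interior(A)$. This is a closed condition, so it holds on a whole flow box through $\Omega_1'\cap\interior(A)$. This contradicts transitivity.
\vspace{3pt}

\emph{Step 2: we may assume that $\Omega_2\cap E_1'\neq\varnothing$.} This is automatic if $|\Omega_1|<|\Omega_2|$. If the areas are equal, we are free to exchange the labels. So it suffices to exclude that both $\Omega_2\cap E_1'$ and $\Omega_1\cap E_2'$ are empty. In that case $\Omega_2=\Omega_1'$ and $\Omega_1=\Omega_2'$ up to sets of zero area. Almost every point of $\Omega_1'$ would then lie in $\DD$, contradicting Step~1.
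\vspace{3pt}

\emph{Step 3: spirals.} A \emph{spiral} in an open set $O\subset A$ is a path $[0,1)\to O$ of infinite width that eventually leaves every compact subset of $O$. We make two observations.

First, suppose that a cross-cut consists of a compact path in $O$ followed by a path $\mu$. Then every spiral in $O$ meets $\mu$, because its tails have infinite width and eventually avoid the first path.

Second, let $D_i$ be a neck, and follow a compact path starting in $\Omega_i$ up to its first exit from $\Omega_i$. Since $\Delta_i$ is proper, $P_i$ maps this half-open path to a spiral in $\Omega_i'$. The same holds for $P_i^{-1}$, with the roles of $\Omega_i$ and $\Omega_i'$ exchanged.

We deduce three facts.
\begin{itemize}
\item[(a)] \emph{Every spiral in $\Omega_2$ meets $E_1'$.} By Step~2, there is a cross-cut consisting of a path in $\Omega_2$ followed by a path in $E_1'$.

\item[(b)] \emph{Every $z\in\EE$ can be joined to $\partial_\pi$ within $\EE\cup E_1'$.} This is clear if $z\in E_2$. Otherwise, join $P_2(z)$ to $\partial_\pi$ within $E_1$. If $D_2$ is a cap, we take the preimage of this path under $P_2$. If $D_2$ is a neck, we stop the path at its first exit from $\Omega_2'$. Its preimage is a spiral in $\Omega_2$ contained in $\EE$. By (a) it reaches $E_1'$, and from there we continue to $\partial_\pi$ within $E_1'$.

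\item[(c)] \emph{Every spiral in $\Omega_1'$ meets $\EE$.} By Step~1 and (b), there is a cross-cut consisting of a path in $\Omega_1'$ followed by a path in $\EE\cup E_1'$. The spiral meets the latter path, and is disjoint from $E_1'$.
\end{itemize}
\vspace{3pt}

\emph{Step 4.} Let $G$ be the component of $\Omega_1\cap\Omega_2'$ containing $\partial_0$, and set
\[
Y:=P_2^{-1}(G),\qquad Y':=P_1(G).
\]
These are connected open neighborhoods of $\partial_0$, disjoint from $\partial_\pi$. Since $Y$ is a component of $\DD$, the homeomorphism $T:Y\to Y'$ has a proper displacement. We claim that
\begin{equation}\label{e:cross}
Y\cap E_1'\neq\varnothing,\qquad Y'\cap\EE\neq\varnothing.
\end{equation}

Assume first that $|G|=|\Omega_1|$. Then $Y'$ has full area in $\Omega_1'$, so it meets the non-empty open set $\Omega_1'\cap\EE$. The set $Y$ avoids this open set, and has the same area as $\Omega_1'$. Hence $|Y\setminus\Omega_1'|>0$, and $Y$ meets $E_1'$.

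Assume now that $|G|<|\Omega_1|$. Then $D_2$ is a neck, and $G$ is a proper subset of both $\Omega_1$ and $\Omega_2'$. Take a path in $\Omega_1$ from $\partial_0$ to a point outside $G$. Its first exit from $G$ is also its first exit from $\Omega_2'$. So $Y$ contains a spiral in $\Omega_2$, and meets $E_1'$ by (a). In the same way, a path in $\Omega_2'$ leaving $G$ shows that $Y'$ contains a spiral in $\Omega_1'$, and $Y'$ meets $\EE$ by (c). This proves~\eqref{e:cross}.
\vspace{3pt}

\emph{Step 5.} By~\eqref{e:cross}, there is a cross-cut $\lambda$ consisting of a path in $Y$ followed by a path in $E_1'$. The latter path avoids $Y'$. By~\eqref{e:cross} and (b), there is a cross-cut $\lambda'$ consisting of a path in $Y'$ followed by a path in $\EE\cup E_1'$. The latter path avoids $Y\cap Y'$.

Lemma~\ref{l:horseshoe} now shows that $T$ has positive entropy on a compact forward invariant subset of $Y\cap\interior(A)$. The return time is bounded on this subset. By the variational principle and Abramov's formula, $\htop>0$.\hfill\qed

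\subsection{Proof of Theorem~\ref{mt:Manning}}
Since $\htop=\hvol$, there is no detour by Theorem~\ref{t:gain}. By Theorem~\ref{t:cover}, for each non-periodic $\eta\in\partial X$ and each $p\in X$ there is a line through $p$ whose backward endpoint is $\eta$. It is unique by Theorem~\ref{t:branching}. We denote by $Y_\eta(p)$ its velocity at $p$.

By uniqueness, $Y_\eta$ is a continuous unit vector field whose graph is invariant under the geodesic flow of $X$. Rays from $p$ to distinct points of $\partial X$ meet only at $p$. So the vectors $Y_\eta(p)$ are distinct, and are cyclically ordered in the circle $S_pX$ as the points $\eta$ are in $\partial X$.

Let $\gamma$ be a non-minimal geodesic of $X$. Limits of lines are lines, so $\dot\gamma(t)$ lies in a complementary interval of the closure of
\[
\big\{Y_\eta(\gamma(t))\ \big|\ \eta\text{ non-periodic}\big\}.
\]
The non-periodic points are dense in $\partial X$. Hence there is a unique $\xi\in\partial X$ such that the two endpoints $v^-(t)\neq v^+(t)$ of this interval are the limits of $Y_\eta(\gamma(t))$ as $\eta$ tends to $\xi$ from either side. The curve $\dot\gamma$ never meets the graphs of the fields $Y_\eta$, so its position in the cyclic order does not change. Thus $\xi$ is independent of $t$.

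The vectors $v^\pm(t)$ are tangent to two distinct lines through $\gamma(t)$, both with backward endpoint $\xi$. If $\gamma(t)$ were outside the closed set $S(\xi)$, this would contradict Theorem~\ref{t:branching}. Therefore $\xi$ is periodic, and $\gamma$ is contained in the strip $S(\xi)$.\hfill\qed

\end{document}
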